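\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Hp}{{\mathbb H}}
\newcommand{\ov}{\overline}
\newcommand{\Teich}{\mathcal{T}}
\newcommand{\QF}{\mathcal{QF}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\MF}{\operatorname{MF}}
\newcommand{\FMF}{\MF^2_{\dagger}}
\newcommand{\QD}{\operatorname{QD}}
\newcommand{\hor}{\operatorname{hor}}
\newcommand{\ver}{\operatorname{ver}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{\rm\bf Theorem}[section]
\newtheorem{proposition}[theorem]{\rm\bf Proposition}
\newtheorem{lemma}[theorem]{\rm\bf Lemma}
\newtheorem{definition}[theorem]{\rm\bf Definition}
\newtheorem{remark}[theorem]{\rm\bf Remark}
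\newtheorem{question}[theorem]{\rm\bf Question}

\begin{document}
\title[Prescribing the foliations at infinity]{Prescribing the measured foliations at infinity of quasi-Fuchsian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a filling pair of measured foliations occurs at infinity of a quasi-Fuchsian manifold if and only if its closed leaves have weight less than $\pi\sqrt{3/2}$. Previously, only sufficiently small multiples of a filling pair were known to occur. We also show that the foliations at infinity do not determine the manifold, even arbitrarily close to the Fuchsian locus, and that in large genus they need not fill. This settles one question of Schlenker for filling pairs and answers two others in the negative.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Notation}
Let $\Sigma_g$ be a closed oriented surface of genus $g\ge2$. We write:

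\smallskip
$\Teich$ for its Teichm\"uller space,

$\F\subset\QF$ for the spaces of marked Fuchsian and quasi-Fuchsian manifolds,

$\QD(X)$ for the space of holomorphic quadratic differentials on $X\in\Teich$,

$\MF$ for the space of measured foliations,

$\hor(\phi)$, $\ver(\phi)$ for the horizontal and vertical foliations of $\phi\in\QD(X)$,

$\phi_\alpha(X)$ for the unique $\phi\in\QD(X)$ with $\hor(\phi)=\alpha$ (see \cite{h-m}),

$E_\alpha(X)=\|\phi_\alpha(X)\|_1$ for the extremal length of $\alpha$,

$\ell_X(\alpha)$ for its hyperbolic length.

\smallskip
\noindent
A pair $(\alpha_1,\alpha_2)$ \emph{fills} if $i(\alpha_1,\beta)+i(\alpha_2,\beta)>0$ for all non-zero $\beta\in\MF$, and $\FMF$ is the set of such pairs. A \emph{curve} is an essential simple closed curve. The \emph{weight} of a curve $\gamma$ in $\alpha$ is the height of the maximal horizontal cylinder of $\phi_\alpha(X)$ homotopic to $\gamma$, or zero if there is none. It does not depend on $X$. Curves of positive weight are the \emph{closed leaves} of $\alpha$.

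\subsection{The foliations at infinity}
For a simply connected domain $\Omega$ in the sphere, let $q_\Omega$ be the Schwarzian derivative of a conformal map from $\Omega$ onto the disc. Given $X,Y\in\Teich$, let $M(X,Y)\in\QF$ be the manifold whose domains of discontinuity $\Omega^+$ and $\Omega^-$ cover $X$ and the mirror image $\ov Y$. Then $q_{\Omega^+}$ descends to a differential $q(X,Y)\in\QD(X)$, which vanishes only if $X=Y$. Since $M(Y,X)$ is the mirror image of $M(X,Y)$, the differential $q_{\Omega^-}$ descends to the mirror image of $q(Y,X)$.

\begin{definition}
The map $\lambda=(\lambda^+,\lambda^-):\QF\setminus\F\to\MF\times\MF$ is given by
$$
\lambda(M(X,Y))=\big(\hor q(X,Y),\ \hor q(Y,X)\big).
$$
\end{definition}

\begin{remark}
This is Schlenker's sign convention \cite{sch-notes,sch-survey}. It agrees with the sign of the first variation formula in \cite{c-m}, whose arguments work for either sign. The opposite sign is discussed in Remark \ref{rem-sign}.
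\end{remark}

The following questions go back to Schlenker \cite{sch-notes}; see also \cite{c-m}.

\begin{question}\label{q-1} Which pairs lie in the image of $\lambda$? \end{question}
\begin{question}\label{q-2} Does $\lambda(M)$ always fill? \end{question}
\begin{question}\label{q-3} Is $\lambda$ injective? \end{question}

\begin{remark}
For the bending laminations of the convex core the answers are known. The bending map is a bijection from $\QF\setminus\F$ onto the filling pairs whose closed leaves have weight less than $\pi$. This is due to Bonahon--Otal \cite{b-o} and Dular--Schlenker \cite{d-s}. Injectivity near $\F$ was proved earlier by Bonahon \cite{bonahon}.
\end{remark}

Earlier results on $\lambda$ concern a neighbourhood of $\F$. Choudhury \cite{choudhury} showed that small multiples of an arational filling pair are realised, uniquely near $\F$, and he conjectured the same for all filling pairs. Choudhury and Markovi\'c \cite{c-m} proved that $\lambda(M)$ fills when $M$ is near $\F$, and that $t\alpha$ is realised for every $\alpha\in\FMF$ and every $0<t<t_0(\alpha)$. Their argument gives no value for $t_0(\alpha)$.

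\subsection{The main results}
We call $\alpha\in\FMF$ \emph{admissible} if every closed leaf of $\alpha_1$ and of $\alpha_2$ has weight less than $\pi\sqrt{3/2}$.

\begin{theorem}\label{thm-main}
Let $g\ge2$.
\begin{enumerate}
\item A filling pair lies in $\lambda(\QF\setminus\F)$ if and only if it is admissible.
\item There is $\alpha\in\FMF$ such that, for every small $t>0$, the pair $t\alpha$ is realised by two non-isometric manifolds. Both converge to the same Fuchsian manifold as $t\to0$.
\item If $g$ is large enough, there is $M\in\QF\setminus\F$ such that $\lambda^+(M)$ and $\lambda^-(M)$ have a common closed leaf. In particular, $\lambda(M)$ does not fill.
\end{enumerate}
\end{theorem}

Part (1) gives the exact value of $t_0(\alpha)$. It is $\pi\sqrt{3/2}$ divided by the largest weight in $\alpha$, and it is infinite if there are no closed leaves. In particular, the image of $\lambda$ is dense and has full measure in $\MF\times\MF$.

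Part (2) answers Question \ref{q-3} and disproves Choudhury's conjecture. (The survey \cite{sch-survey} records uniqueness near $\F$ for all filling pairs, but this is not asserted in \cite{c-m}.) Part (3) answers Question \ref{q-2}. We do not determine which non-filling pairs occur, or whether any occur in small genus.

Let $V(X,Y)$ be twice the renormalised volume of $M(X,Y)$, normalised to vanish on $\F$. Put
$$
W_\alpha(X,Y)=V(X,Y)+E_{\alpha_1}(X)+E_{\alpha_2}(Y).
$$
Schlenker \cite{sch-volumes} observed that the critical points of $W_\alpha$ are the solutions of $\lambda(M)=\alpha$. We derive part (1) from the following theorem.

\begin{theorem}\label{thm-min}
If $\alpha$ is admissible, then $W_\alpha$ attains its minimum on $\Teich\times\Teich$.
\end{theorem}

Part (3) comes from a statement about one annulus.

\begin{theorem}\label{thm-model}
There are an essential closed annulus $K\subset\C/\Z$, with boundary curves $\Gamma_1,\Gamma_2$, and holomorphic quadratic differentials $q_1,q_2$ on a neighbourhood of $K$, such that
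\begin{enumerate}
\item $q_1+q_2=-dw^2$, where $w$ is the coordinate on $\C/\Z$,
\item $\Gamma_j$ is a regular closed horizontal trajectory of $q_j$, for $j=1,2$.
\end{enumerate}
\end{theorem}

\subsection{An outline}
A minimising sequence for $W_\alpha$ can diverge only by pinching or twisting along curves which miss $\alpha_1$ or $\alpha_2$. Suppose a pinched curve has weight $h$. Opening it to a cylinder of height $y$ lowers $V$ by about $3\pi^2/2y$ and raises the extremal length by about $h^2/y$. So admissibility excludes pinching. Twisting is excluded because Dehn filling lowers the renormalised volume. This is Section \ref{sec-min}.

In Section \ref{sec-sym} we study symmetric surfaces on which $\phi_{\alpha_1}$ has multiple zeros. Both extremal lengths are then flat to second order in a plane on which $V$ is a saddle. So the symmetric critical point is not the minimum, which gives part (2).

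Theorem \ref{thm-model} is proved in Section \ref{sec-model}. In Section \ref{sec-proof} we realise $q_1$ and $q_2$, up to scale and a small error, as the Schwarzians of two disjoint domains. We then approximate these domains by quasi-Fuchsian ones.

\section{Renormalised volume and long cylinders}

In this section we collect the estimates used in Sections \ref{sec-min} and \ref{sec-sym}. The letters $C,c$ denote positive constants which may change from line to line. For now they depend only on $g$.

\subsection{The variational principle}
The function $V$ is smooth and symmetric. For a Beltrami differential $\mu$ on $X$ we have
\begin{equation}\label{eq-var}
dV(\mu)=-2\re\int_X q(X,Y)\mu,\qquad dE_\alpha(\mu)=2\re\int_X\phi_\alpha(X)\mu,
\end{equation}
by \cite{k-s,sch-volumes} and \cite{gardiner}. Let $V_C$ be the volume of the convex core and $d$ the Weil--Petersson distance. By \cite{bbb}, \cite{sch-compare} and \cite{brock} respectively,
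\begin{equation}\label{eq-vol}
V\ge0,\qquad |V-2V_C|\le C,\qquad d(X,Y)\le C(1+V_C).
\end{equation}
A zero of $V$ is a critical point, so $V$ vanishes only when $X=Y$.

The Kraus--Nehari inequality states that $|q(X,Y)|\le\frac32\rho_X^2$, where $\rho_X$ is the hyperbolic density. Hence $V$ is Lipschitz for the Teichm\"uller metric. The next statement is immediate from (\ref{eq-var}).

\begin{proposition}[Schlenker]\label{prop-crit}
Let $\alpha\in\FMF$. Then $(X,Y)$ is a critical point of $W_\alpha$ if and only if $X\ne Y$ and $\lambda(M(X,Y))=\alpha$. The critical value is $V(X,Y)+\|q(X,Y)\|_1+\|q(Y,X)\|_1$, which depends only on the isometry class of $M(X,Y)$.
\end{proposition}

\subsection{Stretching a cylinder}\label{sub-cyl}
A \emph{cylinder of height $y$} around a curve $\gamma$ is a conformally embedded copy of $\{0<\im\zeta<y\}/\Z$ with core homotopic to $\gamma$. For a holomorphic function $\phi(\zeta)$ on it, or a differential $\phi(\zeta)d\zeta^2$, let $\langle\phi\rangle$ be the constant Fourier coefficient.

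Suppose $X$ contains a cylinder of height $m$, and let $\tau\in\Hp$ with $\im\tau=y$. Deform the cylinder by the real linear map which fixes $1$ and sends $im$ to $\tau$. The new surface $X_\tau$ depends holomorphically on $\tau$ and contains a cylinder of height $y$. We have $X_{im}=X$, and $X_{\tau+1}$ differs from $X_\tau$ by a Dehn twist about $\gamma$.

The variation $d\tau$ is represented by the Beltrami coefficient $i\,d\tau/2y$ on the cylinder. So (\ref{eq-var}) becomes
\begin{equation}\label{eq-tau}
dV=\im\big(\langle q(X_\tau,Y)\rangle\, d\tau\big),\qquad dE_\alpha=-\im\big(\langle\phi_\alpha(X_\tau)\rangle\, d\tau\big).
\end{equation}

The annular cover associated with $\gamma$ has modulus $\pi/\ell_X(\gamma)$, and the standard collar has modulus at least $\pi/\ell_X(\gamma)-1$. Suppose $X$ contains a cylinder of height $y$. Suppose also that it carries a conformal metric of area $A$ in which every loop homotopic to $\gamma$ has length at least $1$. Then the length--area inequality gives
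\begin{equation}\label{eq-len}
y\le \pi/\ell_X(\gamma)\le A+1.
\end{equation}

\subsection{The complex length}
Normalise $M(X,Y)$ so that $\gamma$ acts by $z\mapsto e^Lz$, where $\re L>0$ and $\log\gamma(z)=\log z+L$ on $\Omega^+$. Set
$$
\omega=\omega(X,Y)=2\pi i/L\in\Hp.
$$
This function is holomorphic in $X$ and antiholomorphic in $Y$, and $\omega(X,X)=2\pi i/\ell_X(\gamma)$. The substitution $z=e^{L\xi}$ identifies $\C^*/\langle\gamma\rangle$ with the torus $\C/(\Z+\omega\Z)$. In it, $\Omega^\pm/\langle\gamma\rangle$ are disjoint annuli homotopic to the horizontal circles.

\begin{lemma}\label{lemma-gap}
We have
$$
0\le\im\omega-\frac{\pi}{\ell_X(\gamma)}-\frac{\pi}{\ell_Y(\gamma)}\le C\big(1+V(X,Y)\big).
$$
\end{lemma}

\begin{proof}
The first inequality is Gr\"otzsch's. For the second we may assume that $\im\omega$ is large, so that $|L|$ is small. Let $B$ be the union of the horizontal circles in the torus which meet the image of the limit set. The other circles are core curves of the two annuli, so they cover area at most $\pi/\ell_X(\gamma)+\pi/\ell_Y(\gamma)$. It remains to bound the area of $B$.

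Fix a large absolute constant $r_0$. For $\xi\in B$ and $r\in[r_0,2r_0]$, consider the point of upper half-space at height $r|Lz|$ above $z=e^{L\xi}$. There is a limit point within $2|Lz|$ of $z$, and the vertical geodesic above it lies in the convex hull. So our point is within distance $1$ of the hull. Moreover, $\gamma$ moves it by $O(1/r_0+|L|)$, which is less than the Margulis constant.

Hence these points, taken modulo $\gamma$, inject into the unit neighbourhood of the convex core. They fill volume $\operatorname{area}(B)\int_{r_0}^{2r_0}r^{-3}dr$. The neighbourhood has volume at most $V_C+C$, because the length of the bending lamination is bounded \cite{bridgeman}. Now apply (\ref{eq-vol}).
\end{proof}

\subsection{The differentials $q$ and $\phi_\alpha$ on a long cylinder}
Suppose $X$ contains a cylinder of height $y$ around $\gamma$. Let $D(\zeta)$ be its lift to $\Omega^+$, and set $\Lambda(X,Y)=\langle SD\rangle$, where $S$ is the Schwarzian derivative. The chain rule gives
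\begin{equation}\label{eq-chain}
\langle q(X,Y)\rangle=\Lambda(X,X)-\Lambda(X,Y).
\end{equation}
Asymptotics of the following kind also appear in \cite{bbvp}.

\begin{lemma}\label{lemma-schw}
For large $y$ we have $\Lambda(X,Y)=2\pi^2/\omega^2+O(e^{-\pi y})$, with absolute constants.
\end{lemma}

\begin{proof}
Write $D=e^{Lu}$. Then $u$ is univalent on the strip, $u(\zeta+1)=u(\zeta)+1$, and $SD=Su-\frac12L^2u'^2$. By Koebe's theorem, the periodic function $u''/u'$ is bounded at distance at least $1$ from the boundary, and it is $O(1/y)$ on the middle line. Its mean lies in $2\pi i\Z$, so the mean is zero.

The Fourier expansion now shows that $u''/u'=O(e^{-\pi y})$ within distance $1$ of the middle line. Since $\langle u'\rangle=1$, both $u'-1$ and $Su$ are $O(e^{-\pi y})$ on that line. Finally, $|L|\le2\pi/y$ and $-L^2/2=2\pi^2/\omega^2$.
\end{proof}

\begin{lemma}\label{lemma-hm}
Let $A,\delta>0$. Suppose that $E_\alpha(X)\le A$, that $i(\alpha,\gamma)=0$, and that $\gamma$ has weight $h\ge0$ in $\alpha$. If $y$ is large in terms of $A$ and $\delta$, then
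$$
y^2|\langle\phi_\alpha(X)\rangle|\le(1+\delta)h^2+\delta.
$$
\end{lemma}

\begin{proof}
Let $\phi=\phi_\alpha(X)$, and assume $y^2|\langle\phi\rangle|\ge\delta$. The $L^1$ bound shows that $\phi$ is bounded at distance at least $1$ from the boundary. So its non-constant Fourier modes decay exponentially towards the middle. At distance at least $\sqrt y$ from the boundary we get $\phi=\langle\phi\rangle(1+O(y^{-2}))$.

A primitive of $\sqrt\phi$ is therefore univalent there. It has a period $P$ with $P^2=\langle\phi\rangle(1+o(1))$, and its image contains a strip parallel to $P$ of width $|P|y(1-o(1))$. This strip projects to a flat cylinder of closed geodesics homotopic to $\gamma$.

Such geodesics realise the intersection number, so $|\im P|=i(\alpha,\gamma)=0$. The flat cylinder is thus horizontal, and $|P|y(1-o(1))\le h$.
\end{proof}

\section{Minimising $W_\alpha$ and the proof of Theorem \ref{thm-min}}\label{sec-min}

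In this section we fix an admissible pair $\alpha$ and a number $W_0>\inf W_\alpha$, and we write $W=W_\alpha$. Constants may depend on $\alpha$ and $W_0$. Let $G_j$ be the stabiliser of $\alpha_j$ in the mapping class group. It contains the Dehn twist about every curve $\gamma$ with $i(\gamma,\alpha_j)=0$.

\subsection{Compactness up to twisting}
We use the following facts from \cite{wolpert}. The Weil--Petersson completion $\ov\Teich$ is a CAT(0) space, obtained by adding the noded surfaces. Mapping class group orbits in $\ov\Teich$ are closed and discrete. A small closed ball about any point is compact modulo the Dehn twists about its nodes. The subset $\Teich$ is convex, and length functions are convex on it.

The next lemma is in the spirit of Wolpert's description of limits of geodesics.

\begin{lemma}\label{lemma-compact}
Suppose $W(X_n,Y_n)\le W_0$. Along a subsequence we can write $X_n=f_nX_n'$ and $Y_n=f_n'Y_n'$, with $f_n\in G_1$ and $f_n'\in G_2$, so that $X_n'\to X'$ and $Y_n'\to Y'$ in $\ov\Teich$. The nodes of $X'$ have zero intersection with $\alpha_1$, and those of $Y'$ with $\alpha_2$.
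\end{lemma}

\begin{proof}
Let $K_j\subset\ov\Teich$ be the closure of $\{X:\ell_X(\alpha_j)\le A\}$. Since $\ell_X(\alpha_j)^2\le CE_{\alpha_j}(X)$, we can choose $A$ so that $X_n\in K_1$, $Y_n\in K_2$, and $K_1\cap K_2$ contains a point $X_0\in\Teich$.

The set $K_j$ is closed, convex and $G_j$-invariant. By the collar lemma, the nodes of its points have zero intersection with $\alpha_j$. So $K_j/G_j$ is a complete, locally compact length space. By the Hopf--Rinow theorem, every bounded sequence in $K_j$ subconverges modulo $G_j$. By (\ref{eq-vol}) we have $d(X_n,Y_n)\le C$, so it suffices to bound $d(X_0,X_n)$.

Because $\alpha$ fills, $K_1\cap K_2$ contains no noded surface. It is compact because $\ell_X(\alpha_1)+\ell_X(\alpha_2)$ is proper on $\Teich$ \cite{ker}. Choose $s$ larger than its diameter, and suppose $d(X_0,X_n)\to\infty$.

Let $A_n\in K_1$ and $B_n\in K_2$ be the points at distance $s$ from $X_0$ on the geodesics to $X_n$ and $Y_n$. The CAT(0) inequality gives $d(A_n,B_n)\to0$. Along a subsequence there are $A_*\in K_1$, $B_*\in K_2$, $a_n\in G_1$ and $b_n\in G_2$ with $d(A_n,a_nA_*)\to0$ and $d(B_n,b_nB_*)\to0$. Orbits are closed and discrete, so $a_nA_*=b_nB_*$ for large $n$. These points lie in $K_1\cap K_2$, and their distance from $X_0$ tends to $s$. This is a contradiction.
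\end{proof}

\subsection{Opening a node}

\begin{lemma}\label{lemma-open}
There are $\eps_0,c_0>0$ with the following property. Suppose $W(X,Y)\le W_0$, and $\gamma$ is a curve with $i(\gamma,\alpha_1)=0$ and $\ell_X(\gamma)<\eps_0$. Then $W(X^*,Y)\le W(X,Y)-c_0$ for some $X^*\in\Teich$.
\end{lemma}

\begin{proof}
Take the collar of $\gamma$ whose boundary circles have length $1$. It is a cylinder of height $m$, which is large when $\eps_0$ is small. Form $X_\tau$ as in Section \ref{sub-cyl}, and write $y=\im\tau$ and $\omega(\tau)=\omega(X_\tau,Y)$.

Give $X_\tau$ the metric $|d\zeta|$ on the cylinder and the hyperbolic metric of $X$ elsewhere. This metric is non-positively curved, so the core circles are shortest in their class. By (\ref{eq-len}),
\begin{equation}\label{eq-len2}
y\le\pi/\ell_{X_\tau}(\gamma)\le y+C.
\end{equation}
By (\ref{eq-chain}) and Lemma \ref{lemma-schw}, for $y$ larger than some $y_0$ we have
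\begin{equation}\label{eq-res}
\langle q(X_\tau,Y)\rangle=-\frac{2\pi^2}{\omega(\tau)^2}-\frac{\ell_{X_\tau}(\gamma)^2}{2}+O(e^{-\pi y}).
\end{equation}
The right side is $O(y^{-2})$. Integrating (\ref{eq-tau}) along paths which travel far up the half-plane, we get
\begin{equation}\label{eq-osc}
|V(X_\tau,Y)-V(X_{\tau'},Y)|\le C/\im\tau+C/\im\tau'.
\end{equation}
In particular, $V(X_\tau,Y)\le C$ for $y>y_0$.

Since $\alpha$ fills, $i(\gamma,\alpha_2)\ge c$ with $c$ independent of $\gamma$. As $\ell_Y(\alpha_2)\le C$, the collar lemma gives $\ell_Y(\gamma)\ge c$. Lemma \ref{lemma-gap} and (\ref{eq-len2}) now show that $0\le\im(\omega(\tau)-\tau)\le C$ for $y>y_0$. The gradient estimate for bounded harmonic functions then gives $|\omega'(\tau)-1|\le C/y$ for $y>2y_0$.

Let $y_1$ be a large constant. By the last estimate there is an integer $k$ with $|\re\omega(k+iy_1)|\le1$, and then
$$
\omega(k+iy)=iy+O(\log y)\qquad(y\ge y_1).
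$$
On this vertical ray, (\ref{eq-res}) gives $y^2\re\langle q\rangle\ge\frac32\pi^2-o(1)$ as $y\to\infty$, with a uniform error.

The largest weight $h$ in $\alpha_1$ satisfies $h^2<\frac32\pi^2$. So by (\ref{eq-tau}) and Lemma \ref{lemma-hm} we can fix $y_1$ so that
$$
\frac{\partial}{\partial y}W(X_{k+iy},Y)=\re\langle q-\phi_{\alpha_1}\rangle\ge\frac{c}{y^2}
$$
at every $y\ge y_1$ where $W(X_{k+iy},Y)\le W_0+1$.

The surface $X_{k+im}$ is the image of $X$ under an element of $G_1$. So (\ref{eq-osc}) gives $W(X_{k+im},Y)\le W(X,Y)+C/m\le W_0+1$. As $y$ decreases from $m$ to $y_1$, the function $W$ therefore decreases, and
$$
W(X_{k+iy_1},Y)\le W(X,Y)+\frac Cm-c\Big(\frac1{y_1}-\frac1m\Big).
$$
This proves the lemma once $m$ is large.
\end{proof}

\subsection{Drilling}
The following is a version of the J{\o}rgensen--Thurston theorem that volumes are well ordered. Geometric limits were used to minimise the renormalised volume by Vargas Pallete \cite{pallete}.

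\begin{proposition}\label{prop-order}
Fix $X,Y\in\Teich$. There are no mapping classes $f_n,f_n'$ for which the sequence $V(f_nX,f_n'Y)$ is strictly decreasing.
\end{proposition}

\begin{proof}
Suppose there are, and let $M_n=M(f_nX,f_n'Y)$. The convex cores have bounded volume, so the number of Margulis tubes is bounded. After passing to a subsequence, there are geodesic links $c_n\subset M_n$, possibly empty, of total length $l_n\to0$, such that the lengths of all other primitive closed geodesics are bounded below.

We use the following results of Bromberg \cite[Theorems 1.2 and 1.3, \S4]{bromberg} and Brock--Bromberg \cite[Theorem 6.2]{b-b}. For large $n$ there is a smooth family of geometrically finite cone metrics $M_{n,\theta}$, $0<\theta\le2\pi$, with cone angle $\theta$ along $c_n$ and $M_{n,2\pi}=M_n$. The conformal boundary is constant, and the singular locus has length $l_{n,\theta}\le Cl_n$. As $\theta\to0$, these metrics and their projective boundaries converge to a complete geometrically finite structure $N_n$ on $M_n\setminus c_n$. Outside the Margulis tubes of $c_n$ and the corresponding cusps, $M_n$ and $N_n$ are bilipschitz with constant tending to $1$.

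The renormalised volume of $M_{n,\theta}$, and of $N_n$, is defined as in \cite{k-s}. One takes the region bounded by the Epstein surfaces of a large multiple of the hyperbolic metric at infinity, and corrects its volume by a boundary integral and a constant.

By the Schl\"afli formula (\cite{r-s}, see also \cite[\S6.2]{bromberg}), the derivative in $\theta$ is $-\frac12l_{n,\theta}$ plus an integral over the Epstein surfaces. That integral is computed in \cite{k-s} from the data at infinity alone. It is the term in (\ref{eq-var}), so it vanishes when the conformal boundary is constant. Integrating in $\theta$, and writing $V$ for twice the renormalised volume, we get
\begin{equation}\label{eq-drill}
0\le V(N_n)-V(M_n)=\int_0^{2\pi}l_{n,\theta}\,d\theta\le Cl_n.
\end{equation}

We claim that, along a subsequence, all $N_n$ are isometric. Their closed geodesics have lengths bounded below. Their convex cores have bounded volume, by (\ref{eq-drill}) and the comparison of the two volumes in \cite{pallete}. By Sullivan's theorem \cite{e-m}, the boundaries of the cores are uniformly bilipschitz to $X\sqcup\ov Y$.

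So for a fixed small $\eps$, the $\eps$-thin part of $N_n$ consists of rank two cusps inside the core. The rest of the unit neighbourhood of the core is connected and has bounded diameter. Hence a subsequence converges geometrically to a geometrically finite manifold $N$ without rank one cusps.

The approximating maps send a truncated convex neighbourhood of the core of $N$ onto a compact core of $N_n$. They induce type-preserving isomorphisms of fundamental groups, which converge algebraically. By Marden's stability theorem \cite{marden}, $N_n$ is a quasiconformal deformation of $N$ with dilatation tending to $1$.

The conformal boundaries of the $N_n$ thus converge in the Teichm\"uller space of $\partial N$. They are all isomorphic to $X\sqcup\ov Y$, so they lie in a discrete set and are eventually constant. A quasiconformal deformation of $N$ is determined by its conformal boundary, and the claim follows.

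Now (\ref{eq-drill}) says that $V(M_n)\le V(N)$ and $V(M_n)\to V(N)$. This is impossible for a strictly decreasing sequence.
\end{proof}

\subsection{Proof of Theorem \ref{thm-min}}
Apply Lemma \ref{lemma-compact} to a minimising sequence $(X_n,Y_n)$. If $X'$ had a node $\gamma$, then Lemma \ref{lemma-open} would apply to the curve $f_n\gamma$ for large $n$. This would give $\inf W\le\inf W-c_0$. So $X'\in\Teich$, and likewise $Y'\in\Teich$.

Since $V$ is Lipschitz for the Teichm\"uller metric, $(f_nX',f_n'Y')$ is also a minimising sequence. Both extremal lengths are constant along it. If the infimum were not attained, $V$ would be strictly decreasing along a subsequence. This contradicts Proposition \ref{prop-order}. \qed

\section{A family of symmetric surfaces}\label{sec-sym}

In this section we prepare the proof of the second part of Theorem \ref{thm-main}.

\subsection{Constructing $X_\y$}
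Let $n=g+1$ if $g$ is odd, and $n=2g$ if $g$ is even. On the sphere consider
$$
\varphi=-\frac{n^2}{4\pi^2}\,\frac{z^{n-2}\,dz^2}{(z^n-1)^2}.
$$
Its critical graph consists of $n$ rays from $0$ to $\infty$, each of length $1/2$. They separate $n$ half-infinite horizontal cylinders of circumference $1$, which we number cyclically and truncate at a common height.

If $g$ is odd, we double the resulting surface. If $g$ is even, we glue boundary circle $j$ to boundary circle $j+g$ by the antipodal map $z\mapsto-1/\ov z$. In both cases we obtain a surface of genus $g$ made of an even number $k$ of cylinders. Let $\gamma_1,\dots,\gamma_k$ be their cores.

For $\y\in\R_{>0}^k$, let $X_\y\in\Teich$ be the surface in which cylinder $j$ has height $y_j$. We denote its flat differential again by $\varphi$. Put
$$
\one=(1,\dots,1),\qquad \e=(e_1,\dots,e_k),\quad e_j=(-1)^j.
$$
Then $\sum e_j=0$, and the two sides of each edge of the critical graph lie in cylinders of opposite signs.

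The maps $z\mapsto e^{2\pi i/n}z$ and $z\mapsto\ov z$ act on every $X_{y\one}$. A holomorphic quadratic differential invariant under the first map vanishes to order at least $n-2$ at each zero of $\varphi$. So it is a constant multiple of $\varphi$. Using the second map as well, we find that
\begin{equation}\label{eq-symm}
q(X_{y\one},X_{y'\one})\in\R\varphi.
\end{equation}

\subsection{The extremal lengths}
Let $\beta_1=\gamma_1+\dots+\gamma_k$ and $\beta_2=\ver(\varphi)$. The class $\beta_2$ does not depend on $\y$, and
\begin{equation}\label{eq-lin}
E_{\beta_2}(X_\y)=y_1+\dots+y_k.
\end{equation}
The next lemma uses the multiple zeros of $\varphi$. A related logarithmic effect was found by Rees \cite{rees}.

\begin{lemma}\label{lemma-flat}
For fixed $y>1$ we have $E_{\beta_1}(X_{y\one+\delta\e})\le E_{\beta_1}(X_{y\one})+o(\delta^2)$ as $\delta\to0$.
\end{lemma}

\begin{proof}
We prove this for $y\beta_1$, whose extremal length on $X_{y\one}$ is $ky$. On $X_{y\one+\delta\e}$, let $v$ be the flat distance to the critical graph, taken with the sign $e_j$ in cylinder $j$. It is harmonic away from the middle circles of the cylinders.

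Choose a smooth logarithmic cut-off $\chi$. It vanishes within distance $|\delta|^{1/2}$ of the zeros of $\varphi$, equals $1$ at distance at least $1/5$ from them, and satisfies
$$
|\nabla\chi|=O(|\delta|^{-1/2}),\qquad \int|\nabla\chi|^2=O\big(1/\log(1/|\delta|)\big).
$$

Put $u=v-\delta\chi/2$. It equals $v$ near the zeros and has no other critical points. So $\{u=0\}$ is a graph isotopic to the critical graph. On the middle circle of cylinder $j$ we have $u=e_jy/2$. Therefore $|du|$ is a measured foliation in the class $y\beta_1$.

The minimal norm property \cite{gardiner} bounds its extremal length by
$$
\int|\nabla u|^2=ky-\delta\int\nabla v\cdot\nabla\chi+\frac{\delta^2}4\int|\nabla\chi|^2.
$$
The middle term is zero because $v$ is harmonic near the support of $1-\chi$.
\end{proof}

\subsection{The Hessian of $V$}

\begin{lemma}\label{lemma-saddle}
If $N$ is large, then $(N,N)$ has a neighbourhood in which, whenever $y\ne y'$, the function
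$$
(\delta,\delta')\mapsto V(X_{y\one+\delta\e},X_{y'\one+\delta'\e})
$$
has an indefinite Hessian at the origin.
\end{lemma}

\begin{proof}
Deforming all $k$ cylinders as in Section \ref{sub-cyl} gives surfaces $X(\tau)$, $\tau\in\Hp^k$, with $X(i\y)=X_\y$. Let $\omega_j(\tau,\tau')$ and $\Lambda_j(\tau,\tau')$ be the quantities attached to cylinder $j$ and the manifold $M(X(\tau),X(\tau'))$.

They are holomorphic in $(\tau,\ov{\tau'})$. For $\Lambda_j$, note that a small change of $\tau$ can be made without deforming a thin band in each cylinder. On that band, the lift $D$ varies holomorphically by the Ahlfors--Bers theorem.

Consider the flat metric restricted to the union of cylinder $j$ and the unit neighbourhood of the critical graph. Applying (\ref{eq-len}) to it gives $\pi/\ell_{X(\tau)}(\gamma_j)=\im\tau_j+O(1)$ when all heights are large. So, as $N\to\infty$, the functions $\omega_j(N\tau,N\tau')/N$ converge to $\tau_j-\ov{\tau_j'}$ on the set $\tau=\tau'$.

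These functions take values in $\Hp$, and $\tau=\tau'$ is a set of uniqueness for holomorphic functions of $(\tau,\ov{\tau'})$. Hence the convergence holds everywhere, locally uniformly. By Lemma \ref{lemma-schw},
$$
N^2\Lambda_j(N\tau,N\tau')\to 2\pi^2\big(\tau_j-\ov{\tau_j'}\big)^{-2}
$$
locally uniformly, and therefore with all derivatives.

Now use (\ref{eq-tau}), (\ref{eq-chain}), the symmetry of $V$, and its vanishing on the diagonal. They give, in $C^\infty$ on compact sets,
$$
NV(X_{N\y},X_{N\y'})\to\sum_j v(y_j,y_j'),\qquad v(y,y')=\frac{\pi^2}2\Big(\frac1y+\frac1{y'}-\frac4{y+y'}\Big).
$$

Let $\Delta_N(y,y')$ be the Hessian determinant of the left side at $(y\one,y'\one)$, in the directions $(\e,0)$ and $(0,\e)$. Then, in $C^\infty$,
$$
\Delta_N\to k^2\det\operatorname{Hess}v=-\frac{3\pi^4k^2\,(y-y')^2}{y^3y'^3(y+y')^2}.
$$
Each $\Delta_N$ is symmetric. It vanishes when $y=y'$, because $V$ and $dV$ vanish on the diagonal. So it vanishes there to second order, and $\Delta_N/(y-y')^2$ converges locally uniformly to a negative function. This proves the lemma.
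\end{proof}

\section{Lenses and the proof of Theorem \ref{thm-model}}\label{sec-model}

In this section we construct the annulus of Theorem \ref{thm-model} as the image of the strip $R=\{0\le\im\zeta\le1\}$. We want periodic functions $a$ and $b$, positive on the lower and the upper boundary line respectively. A primitive $z$ of $\sqrt{a+b}$ must be injective and have a purely imaginary period. The image of $R$ will be a zigzag, built from two pieces.

\subsection{Lenses}

\begin{definition}
A lens is a triple $(a,b,z)$ with the following properties.
\begin{enumerate}
\item The functions $a,b$ are holomorphic and decay exponentially in the strip $-1<\im\zeta<2$. Moreover, $a>0$ on $\R$ and $b>0$ on $\R+i$.
\item On $R$ we have $z'^2=a+b\ne0$. Near both ends of $R$ we have $|\arg(a+b)|\le\pi/4$.
\item The map $z$ is injective on $R\cup\{\pm\infty\}$.
\end{enumerate}
\end{definition}

We also call the compact image of $z$ a lens, and we call $z(-\infty)$ and $z(+\infty)$ its initial and terminal \emph{corners}. At each corner the lens \emph{points right} or \emph{left}, according to the sign of $\re z'$ near that end.

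Lenses can be translated and dilated. They can also be moved by a glide reflection $\iota(z)=z_0-\ov z$, by passing to the triple
\begin{equation}\label{eq-mirror}
\Big(\ov{b(\ov\zeta+i)},\ \ov{a(\ov\zeta+i)},\ \iota\big(z(\ov\zeta+i)\big)\Big).
\end{equation}
We shall use repeatedly that a holomorphic function on a convex set is injective if its derivative lies in an open half-plane bounded by a line through $0$.

\subsection{A lens which drifts}

\begin{lemma}\label{lemma-drift}
There is a lens with $\re z'>0$ on $R$ such that $\eta=\arg\big(z(+\infty)-z(-\infty)\big)$ lies in $(0,1/10]$.
\end{lemma}

\begin{proof}
Let $\nu=1/10$, and for small $t>0$ put
$$
a=\cosh^{-2}(\nu\zeta),\qquad b=t\cosh^{-2}\big(\nu(\zeta-i)-1\big).
$$
On $R$ both have argument at most $2\nu$ in absolute value. So $|\arg z'|\le\nu$, and we have a lens. Since $b/a=O(t)$, expanding the square root and moving the contour to $\R+i$ gives
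$$
\im\int_\R\sqrt{a+b}\,d\zeta=\frac{t\sin\nu}2\int_\R\frac{\sinh\nu x}{\cosh^2(\nu x-1)}\,dx+O(t^2).
$$
The last integral is positive.
\end{proof}

\subsection{A lens which turns around}

\begin{lemma}\label{lemma-turn}
For every $\eta>0$ there is a lens $U$ which points right at its initial corner $0$ and left at its terminal corner $p$, and which satisfies:
\begin{enumerate}
\item $-\eta<\arg z<\pi+\eta$ on $U\setminus\{0\}$, and $|\arg p-\pi|<\eta$;
\item $\re z>\re p$ on $U\setminus\{p\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a small $\eps>0$, and let $B=\log(1/\eps)$. Consider the piecewise linear functions which are constant outside $[0,5]$ and take the following values:
$$
\begin{array}{c|cccccc}
x&0&1&2&3&4&5\\ \hline
\theta&\eps&2\pi&2\pi&\eps&\eps&-\eps\\
\beta&-B&-B&B&B&B&B
\end{array}
$$
Convolving with a narrow Gaussian changes them by less than $\eps/2$ on $\R$. It produces entire functions $\theta,\beta$ which are real on $\R$ and bounded on horizontal strips. Let $\Phi$ be a real primitive of $\theta$. For $\delta$ much smaller than $\eps$, set
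$$
a(\zeta)=e^{\Phi(\delta\zeta)/\delta},\qquad b(\zeta)=a(\zeta-i)\,e^{\beta(\delta(\zeta-i))}.
$$
These have the required positivity and decay.

Write $\zeta=x/\delta+is$, with $0\le s\le1$. Uniformly on $R$,
$$
a+b=e^{\Phi(x)/\delta}\,e^{is\theta(x)}\big(1+e^{\beta(x)-i\theta(x)}+O(\delta)\big).
$$
The last factor stays away from zero. Its argument, followed continuously, is $O(\eps)$ for $x\le2$ and $2\pi-\theta(x)+O(\eps)$ for $x\ge2$. So the primitive $z$ of $\sqrt{a+b}$ with $z(-\infty)=0$ satisfies
$$
\arg z'=\begin{cases} s\theta/2+O(\eps),& x\le2,\\ \pi-(1-s)\theta/2+O(\eps),& x\ge2.\end{cases}
$$
Thus $-C\eps\le\arg z'\le\pi+C\eps$ everywhere, with $C$ absolute. Also, $|\arg z'|\le C\eps$ for $x\le0$, and $|\arg z'-\pi|\le C\eps$ for $x\ge3$.

For $x\le4$ we have $\theta\ge\eps/2$. The function $z''/z'$ equals $\theta(x)/2+O(\delta)$, and its derivative is $O(\delta)$. Integration by parts along horizontal lines gives
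$$
z=\frac{2z'}{\theta(x)}\big(1+O(\delta)\big)\qquad(x\le4).
$$
Hence $\re(z'/z)>0$, so $\log z$ is injective on $\{x\le4\}$. There $\arg z=\arg z'+O(\delta)$ varies by less than $2\pi$. So $z$ is injective on this set too.

On $\{x\ge3\}$ the map $z$ is injective because $\re z'<0$. Its values stay in the convex cone $|\arg z-\pi|\le C\eps$, which contains $z'$ and the values at $x=3$.

Finally, $|z|=O(e^{\Phi(3)/2\delta})$ for $x\le3$. For $x\ge4$, the quantity $-\re z$ is at least a constant times $e^{\Phi(4)/2\delta}$, which is much larger. This proves injectivity on $R\cup\{\pm\infty\}$. It also proves (2), because $\re z$ decreases along horizontal lines when $x\ge3$. Property (1) holds once $C\eps<\eta$.
\end{proof}

\subsection{The zigzag}
Take $\eta$ from Lemma \ref{lemma-drift}, and then $U$ from Lemma \ref{lemma-turn}. For large $D$, let $I$ be the segment from $-De^{i\eta}$ to $0$, and let
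$$
\iota(z)=p-De^{-i\eta}-\ov z.
$$
Then $\iota(I)$ starts at $p$ and has direction $\pi-\eta$. The map $\iota^2$ is the translation by $2i(D\sin\eta+\im p)$.

By Lemma \ref{lemma-turn}, $I\cap U=\{0\}$ and $U\cap\iota(I)=\{p\}$. Also, $I\cap\iota(I)=\emptyset$, because $p$ lies above the line through $I$. For large $D$, all other pairs among the sets $\iota^j(I)$ and $\iota^j(U)$ are either images of these three pairs or lie at different heights. So only consecutive sets meet, and they meet in one point.

Divide $I$ into $m$ equal segments. Replace each one by the dilated and translated copy of the drifting lens which has the same endpoints. Extend by the powers of $\iota$.

Apart from its corners, each small lens lies strictly between the vertical lines through its corners. Near $0$ the lens $U$ lies to the right of $0$, and near $p$ it lies to the right of $p$. Away from these two points we can use compactness. So for large $m$ we get a chain of lenses $(a_j,b_j,z_j)$, $j\in\Z$, with the following properties:

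\begin{itemize}
\item only consecutive lenses meet, and they meet only in their common corner;
\item consecutive lenses point the same way at that corner;
\item lens $j+m+1$ is obtained from lens $j$ by (\ref{eq-mirror}).
\end{itemize}

\subsection{Proof of Theorem \ref{thm-model}}
For large $T$ put
$$
a(\zeta)=\sum_j a_j(\zeta-jT),\qquad b(\zeta)=\sum_j b_j(\zeta-jT).
$$
These functions have period $2(m+1)T$. We have $a>0$ on $\R$ and $b>0$ on $\R+i$.

Fix $r$ so that $|\arg(a_j+b_j)|\le\pi/4$ on $R\cap\{|\re\zeta|\ge r\}$, for all $j$. Then $|\arg(a+b)|\le\pi/4$ on each rectangle
$$
R_j=R\cap\{jT+r\le\re\zeta\le(j+1)T-r\}.
$$
Also, $(a+b)(\zeta+jT)\to a_j+b_j$ locally uniformly as $T\to\infty$. So $a+b$ has no zeros in $R$ when $T$ is large.

Let $z$ be the primitive of $\sqrt{a+b}$ with $z(0)=z_0(0)$ and with $z'(0)$ close to $z_0'(0)$. Consecutive lenses point the same way, so the branches of the square root match across each $R_j$. By the exponential decay, for each $j$ we have
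$$
z(\zeta+jT)-z_j(\zeta)\to0\quad\text{uniformly on }R\cap\{|\re\zeta|\le T/2\}.
$$

The symmetry of the chain shows that $z(\zeta+(m+1)T)+\ov{z(\ov\zeta+i)}$ is constant. Hence the period $P$ of $z$ is purely imaginary. It converges to the non-zero translation vector of $\iota^2$.

We claim that $z$ is injective on $R$ for large $T$. Otherwise, take $T\to\infty$ and distinct points $\zeta_T,\zeta_T'$ with the same image. By periodicity we may assume that both lie within a bounded number of periods of the origin. Along a subsequence, each determines a limit point of the chain, and the two limits coincide.

If the limit is not a corner, this contradicts the local injectivity of $z_j$. If it is a corner, both points eventually lie in one rectangle $R_j$. There $\re z'$ has constant sign, which is again a contradiction.

So $w=z/P$ embeds $R/2(m+1)T\Z$ as an essential annulus $K\subset\C/\Z$. Set
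$$
q_1=|P|^{-2}a\,d\zeta^2,\qquad q_2=|P|^{-2}b\,d\zeta^2.
$$
Then $q_1+q_2=|P|^{-2}dz^2=-dw^2$, and the two boundary curves are the required trajectories. \qed

\section{Proof of Theorem \ref{thm-main}}\label{sec-proof}

\subsection{Proof of Theorem \ref{thm-main}: Part I}
Every admissible pair is realised, by Theorem \ref{thm-min} and Proposition \ref{prop-crit}.

Conversely, suppose that $q(X,Y)$ has a horizontal cylinder of height $h$. It lifts to a Euclidean strip of width $h$, which is a proper subset of the universal cover. In the flat coordinate, the Schwarz lemma gives $\rho_X<\pi/h$ on the middle line of the strip. The Kraus--Nehari inequality then gives $1<\frac32\pi^2/h^2$. The same applies to $q(Y,X)$. \qed

\subsection{Proof of Theorem \ref{thm-main}: Part II}
Fix $N$ as in Lemma \ref{lemma-saddle}, and let $\alpha=(N\beta_1,\beta_2)$. These are the horizontal and vertical foliations of $\varphi$ on $X_0=X_{N\one}$. By \cite{g-m} they fill, and $X_0$ is the unique minimum of $E=E_{\alpha_1}+E_{\alpha_2}$. We have
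$$
W_{t\alpha}(X,Y)=V(X,Y)+t^2\big(E_{\alpha_1}(X)+E_{\alpha_2}(Y)\big).
$$

Fix a compact neighbourhood of $(X_0,X_0)$. Let $M_t$ minimise $W_{t\alpha}$ on it. Let $M_t'$ minimise $W_{t\alpha}$ on its intersection with the plane $\{(X_{y\one},X_{y'\one})\}$.

Both minima are at most $t^2E(X_0)$. So any limit point as $t\to0$ satisfies $V=0$, hence $X=Y$, and then $E(X)\le E(X_0)$. Thus both $M_t$ and $M_t'$ converge to $(X_0,X_0)$. For small $t$ they are interior points, and $M_t$ is a critical point.

At $M_t'=(X,Y)$, the differential $q(X,Y)-t^2\phi_{\alpha_1}(X)$ is a real multiple of $\varphi$, by (\ref{eq-symm}). The derivative of $W_{t\alpha}$ in $y$ vanishes, so by (\ref{eq-tau}) this multiple is zero. The same holds on $Y$. So $M_t'$ is also a critical point, and in particular $y\ne y'$.

Now move $M_t'$ in the $(\delta,\delta')$-plane of Lemma \ref{lemma-saddle}. The first derivative of $V$ in this plane vanishes, by (\ref{eq-symm}) and $\sum e_j=0$. So $V$ decreases quadratically along some line. Along that line $E_{\alpha_2}$ is constant, by (\ref{eq-lin}). By Lemma \ref{lemma-flat}, $E_{\alpha_1}$ increases by at most $o(\delta^2)$.

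Therefore $M_t'$ is not a local minimum, and $W_{t\alpha}(M_t)<W_{t\alpha}(M_t')$. By Proposition \ref{prop-crit}, both manifolds realise $t\alpha$ and they are not isometric. \qed

\subsection{Proof of Theorem \ref{thm-main}: Part III}
Take $K$, $\Gamma_j$ and $q_j$ from Theorem \ref{thm-model}. We regard differentials on $\C/\Z$ as functions of $w$. Fix $H$ with $K\subset\{|\im w|<H\}$, and put $\ell=\pi/2H$.

\smallskip
\noindent\emph{Step 1: a stable condition.}
Suppose $\psi$ is holomorphic and sufficiently close to $q_j$ on a fixed neighbourhood of $\Gamma_j$. Then the natural coordinate of $\psi$ is close to that of $q_j$. So $\psi$ has a regular closed geodesic near $\Gamma_j$. This geodesic is horizontal if $P_j(\psi)=\int_{\Gamma_j}\sqrt\psi\,dw$ is real.

Consider a continuous family of such pairs $(\psi_{1,s},\psi_{2,s})$, where $s\in[-s_0,s_0]^2$. We call it \emph{good} if $\pm\im P_j(\psi_{j,s})>0$ whenever $s_j=\pm s_0$. This is an open condition. By the Poincar\'e--Miranda theorem, a good family has a parameter at which both differentials have closed horizontal trajectories.

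The function $q_j$ is not constant. Otherwise both $q_1$ and $q_2$ would be constant, hence positive, while their sum is $-1$. By Walsh's theorem, trigonometric polynomials are dense in the continuous functions on $\Gamma_j$. So there is a trigonometric polynomial $\sigma_j$ of mean zero with
$$
\im\int_{\Gamma_j}\sigma_j\,q_j^{-1/2}\,dw>0.
$$
For small $s_0$, the family $(q_j+s_j\sigma_j)_{j=1,2}$ is good.

By Runge's theorem, we can approximate $q_1$ near $K$ by a trigonometric polynomial $Q$ so closely that
$$
Q_1=Q+s_1\sigma_1,\qquad Q_2=-1-Q+s_2\sigma_2
$$
is still a good family. The means $m_j$ of $Q_j$ do not depend on $s$, and $m_1+m_2=-1$.

\smallskip
\noindent\emph{Step 2: two disjoint domains.}
Let $p_j$ be the trigonometric polynomial of mean zero with $\ell^2p_j'-p_j'''=Q_j-m_j$. The sum $p_1+p_2$ does not depend on $Q$, and it is $O(s_0)$. For small $\eps>0$ set
$$
u_j=w+\eps p_j,\qquad L_j=\ell+\frac{i\eps\im m_j}{\ell},\qquad \ell_j=\ell-\frac{\eps\re m_j}{\ell}.
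$$
Note that $L_2=\ov{L_1}$. The map $D_j=e^{L_ju_j}$ is univalent on the strip $|\im w|<\pi/2\ell_j$. Let $\Omega_j$ be its image. Since $e^{\ell_jw}$ maps this strip onto a half-plane,
$$
D_j^*q_{\Omega_j}=\tfrac12\big(L_j^2u_j'^2-\ell_j^2\big)-Su_j=\eps Q_j+O(\eps^2).
$$

Let $r(z)=-\ov z$, and put $\Omega^+=\Omega_1$ and $\Omega^-=r(\Omega_2)$. Both domains are invariant under $z\mapsto e^{L_1}z$. The two boundary arcs of $\Omega_j$ are graphs over $\log|z|$. At $\log|z|=\ell x$, for $0\le x\le1$, their arguments are
$$
\pm\frac\pi2+\eps\Big(\pm\frac{\pi\re m_j}{2\ell^2}+\frac{x\im m_j}{\ell}+\ell\im p_j(x\pm iH)\Big)+O(\eps^2).
$$
Summing over $j$ gives $\pm\pi\mp\eps\big(\pi/2\ell^2+O(s_0)\big)+O(\eps^2)$.

The map $r$ replaces $\arg z$ by $\pi-\arg z$. So if $s_0$ and then $\eps$ were chosen small, $\Omega^+$ and $\Omega^-$ project to annuli with disjoint closures in the torus $\C^*/\langle e^{L_1}\rangle$. They are separated by two annular \emph{gaps}.

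Suppose $(\widetilde\Omega^+,\widetilde\Omega^-)$ is a pair of domains close to $(\Omega^+,\Omega^-)$ in the sense of Carath\'eodory, and invariant under $z\mapsto e^Lz$ with $L$ close to $L_1$. We attach to it the periodic differentials
\begin{equation}\label{eq-pull}
\eps^{-1}\big(e^{Lu_1}\big)^*q_{\widetilde\Omega^+},\qquad \eps^{-1}\big(e^{\ov Lu_2}\big)^*q_{r(\widetilde\Omega^-)},
\end{equation}
defined near $\Gamma_1$ and $\Gamma_2$. By the kernel theorem, they depend continuously on the domains and on $L$. For $(\Omega^+,\Omega^-)$ itself they form a good family when $\eps$ is small. We fix such an $\eps$.

\smallskip
\noindent\emph{Step 3: closing the gaps.}
Parametrise each gap by $(\R/2\pi\Z)\times[0,1]$, smoothly in $s$. Draw in it the graph of $\frac12+(\frac12-\frac1n)\sin nx$. The lifts of the two graphs, together with $0$ and $\infty$, form a Jordan curve. Its complementary domains $\Omega_n^\pm$ contain $\Omega^\pm$.

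The graphs become dense in the gaps as $n\to\infty$. So $\Omega_n^\pm\to\Omega^\pm$ in the sense of Carath\'eodory, uniformly in $s$. Fix $n$ so large that (\ref{eq-pull}) is a good family for $(\Omega_n^+,\Omega_n^-)$.

Choose diffeomorphisms $\C^*/\langle e^\ell\rangle\to\C^*/\langle e^{L_1}\rangle$, depending smoothly on $s$, which lift to maps $f_s$ taking the right and left half-planes onto $\Omega_n^+$ and $\Omega_n^-$. Each $f_s$ is a quasiconformal map of the sphere fixing $0$ and $\infty$. Its Beltrami coefficient $\mu_s$ is invariant under $z\mapsto e^\ell z$, and it depends continuously on $s$.

\smallskip
\noindent\emph{Step 4: closed surfaces.}
We claim that for every $\varrho$ and all large $g$ there is a hyperbolic surface of genus $g$ with a simple closed geodesic $\gamma$ of length $\ell$ whose $\varrho$-neighbourhood is an embedded collar.

By Scott's theorem \cite{scott}, a finite cover of a suitable genus two surface has such a geodesic. Pass to a cyclic cover of large degree, dual to a non-separating geodesic disjoint from $\gamma$. The collar lifts, and some lift of that geodesic misses it. Cut along this lift and insert a hyperbolic surface of any positive genus with two geodesic boundary components. This proves the claim.

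Choose such surfaces with $\varrho=\varrho_g\to\infty$ as $g\to\infty$. Let their Fuchsian groups preserve the imaginary axis, with $\gamma$ acting by $z\mapsto e^\ell z$. Restrict $\mu_s$ to the $\varrho_g$-neighbourhoods of the axis of $\gamma$ in the two half-planes. Extend it invariantly under the group, and by zero elsewhere.

The resulting coefficients define manifolds $M_{s,g}\in\QF$, which depend continuously on $s$. As $g\to\infty$, the coefficients converge almost everywhere to $\mu_s$, with norms bounded away from $1$. So the solutions which agree with $f_s$ at $0,1,\infty$ converge to $f_s$, uniformly on the sphere and in $s$. Hence the domains of discontinuity converge to $\Omega_n^\pm$, and the complex length of $\gamma$ converges to $L_1$.

For large $g$, the differentials (\ref{eq-pull}) attached to $M_{s,g}$ therefore form a good family. By Step 1 there is an $s$ for which both Schwarzians at infinity of $M_{s,g}$ have a regular closed horizontal trajectory homotopic to $\gamma$. This manifold is not Fuchsian, and $\gamma$ is a closed leaf of both $\lambda^+(M_{s,g})$ and $\lambda^-(M_{s,g})$. \qed

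\begin{remark}\label{rem-sign}
The Dehn twist about $\gamma$ fixes $\lambda(M_{s,g})$ and acts freely on $\QF$. So $\lambda$ has an infinite fibre in large genus.

Part (3) and this consequence also hold for the opposite sign convention, that is, for the vertical foliations. To see this, repeat Part III with $q_1,q_2=-\frac12\pm\frac14\cos2\pi w$ and with $\Gamma_1=\Gamma_2=\R/\Z$, which is a vertical trajectory of both. In Step 1, replace $P_j$ by $iP_j$.
\end{remark}

\end{document}
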